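# Simply connected minimal hypersurfaces of every admissible type in the five-dimensional sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $k$ the connected sum of $k$ copies of $S^2\times S^2$ embeds minimally in the round five-sphere. Consequently, every closed, simply connected hypersurface of $\mathbb S^5$ is homeomorphic to an embedded minimal one. The same construction realizes every closed $2$-connected $6$-manifold in $\mathbb S^7$ and infinitely many rational homology spheres in $\mathbb S^6$. The hypersurfaces arise by fusing a singular minimal hypersurface with a pencil of great spheres, under symmetries which exchange the two sides. We also estimate their volumes and Morse indices.

## 1 Introduction

A hypersurface of the unit sphere $\mathbb S^{n+1}$ is minimal if its mean curvature vanishes. The simplest closed, embedded examples are the equator and the Clifford products of two spheres. For $n=2$, Lawson [14] showed that every closed orientable surface occurs. For $n\ge3$ the corresponding realization problem is largely open. In 1993, Hsiang [9, Problem 6] asked whether arbitrary connected sums of products of spheres embed minimally in $\mathbb S^{n+1}$ (see also the account in [11]). For simply connected hypersurfaces of $\mathbb S^5$, his question is the whole realization problem up to homeomorphism.

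The reduction to an ordinary differential equation introduced in [10] has produced non-equatorial hyperspheres [8, 23] and various products and bundles [2, 4, 5, 13]. Hyperspheres in the remaining odd dimensions were recently obtained in [16]. Kapouleas and Zou [11] constructed connected sums of many copies of $S^1\times S^2$ in $\mathbb S^4$ by gluing. Equivariant min-max methods have given connected sums of many copies of $S^1\times S^{n-1}$ in low dimensions [12], as well as spheres, circle bundles and Seifert manifolds in $\mathbb S^4$ [24, 25]. In all these works, infinitely many topological types in a fixed dimension arise only through large fundamental groups. To our knowledge, no round sphere was known to contain infinitely many simply connected types, and $\#_k(S^2\times S^2)$ had not been realized for any $k\ge2$.

Here we answer Hsiang's question for connected sums of copies of $S^2\times S^2$ and of $S^3\times S^3$. Let $X_4=S^2\times S^2$ and $X_6=S^3\times S^3$, and let $X_5$ be the closed, simply connected spin $5$-manifold with $H_2=\mathbb Z_2\oplus\mathbb Z_2$. Set $c_4=\frac\pi2$, $c_5=2$ and $c_6=\frac32$. The group $\mathcal G_k$ and the singular minimal hypersurfaces $\Lambda$ and $D$ are defined in Section 2.

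**Theorem 1.1.** *For each $n\in\{4,5,6\}$ and each $k\ge1$ there is a closed, embedded, $\mathcal G_k$-invariant minimal hypersurface $\Sigma_k\subset\mathbb S^{n+1}$ with the following properties.*

1. *$\Sigma_k$ is diffeomorphic to $\#_kX_n$.*
2. *The volume of $\Sigma_k$ is strictly less than $c_n\mathcal H^n(\mathbb S^n)$. As $k\to\infty$, $\Sigma_k$ converges as a varifold to $\Lambda$ with multiplicity one.*
3. *$\Sigma_k$ contains $\Lambda\cap D$ and divides $\mathbb S^{n+1}$ into two congruent domains.*
4. *The Morse index of $\Sigma_k$ is at least $2k+1$.*

**Corollary 1.2.**

1. *A closed, simply connected $4$-manifold is homeomorphic to an embedded minimal hypersurface of $\mathbb S^5$ if and only if it is homeomorphic to a smooth hypersurface of $\mathbb S^5$. This happens exactly for $S^4$ and $\#_k(S^2\times S^2)$, $k\geq1$.*
2. *Every closed, smooth, $2$-connected $6$-manifold embeds minimally in $\mathbb S^7$.*
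3. *$\mathbb S^6$ contains embedded minimal rational homology spheres of infinitely many homotopy types and of uniformly bounded volume.*

We use side-exchanging symmetries, as do Schulz and Wiygul [18]. They fuse two intersecting minimal surfaces in $\mathbb S^3$ into a one-parameter family, and impose half-turns which exchange the two sides, so that every competitor contains the axes. A strict area inequality separates the solution from the ends of the family, and the symmetries constrain its topology. Our treatment of $\Lambda$ and $D$ resembles this scheme, with a different variational problem. In [18] the ends of the family are equivariantly stable, and the solution is a mountain pass between them. Our ends can be deformed to decrease volume, so we minimize instead. The result is a Plateau problem in the spirit of Lawson [14]. The use of unstable cones to produce smooth hypersurfaces goes back to Hsiang [8].

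Theorem 1.1 and Corollary 1.2 are proved in Section 5. We do not settle Hsiang's question for other connected sums; Remark 4.2 explains where the method stops.

## 2 Structure of equivariant hypersurfaces in the sphere

This section introduces the group action and determines the topology of a class of invariant hypersurfaces, which need not be minimal. Let $V$ be an $n$-dimensional Euclidean space equipped with the following data.

| | $n=2p\in\{4,6\}$ | $n=5$ |
|---|---|---|
| $V$ | $\mathbb R^p\times\mathbb R^p$ | traceless symmetric $3\times3$ matrices |
| group $K$ | $\mathrm{SO}(p)\times\mathrm{SO}(p)$ | $\mathrm{SO}(3)$, by conjugation |
| polynomial $P$ | $\lvert a\rvert^2-\lvert b\rvert^2$ | $\det$ |
| involution $\iota$ | $(a,b)\mapsto(b,a)$ | $-\mathrm{id}$ |
| manifold $F$ | $S^{p-1}$ | $\mathbb{RP}^2$ |
| constant $\kappa$ | $n-2$ | $6$ |

We use the following classical facts (see [3]).

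- The isometry $\iota$ normalizes $K$, and $P\circ\iota=-P$. No nonzero vector is fixed by $K$.
- The $K$-orbits in the unit sphere of $V$ are the level sets of $P$. The two extreme ones are copies of $F$ and have codimension at least $2$. The others, called *principal*, are hypersurfaces parallel to the level set $M$ on which $P=0$.
- $M$ is a Clifford or Cartan minimal hypersurface, with $|\mathrm{II}|^2=\kappa$. Each of its sides is a disc bundle over $F$. Its volume is $2\pi^2$, $4\pi^2$, $4\pi^2$ for $n=4,5,6$.

Fix $k\geq1$ and set $d=k+1$ and $\alpha=\frac{\pi}{2d}$. We write
$$\mathbb S=\mathbb S^{n+1}=\{(v,z)\in V\times\mathbb C:|v|^2+|z|^2=1\},\qquad z=x+iy=|z|e^{i\theta},$$
and regard $M$ as a subset of $\{z=0\}$. The two hypersurfaces to be fused are
$$\Lambda=\{P(v)=0\},\qquad D=\{\operatorname{Re}z^d=0\}.$$
The first is the join of $M$ with the circle $C=\{v=0\}$. It is minimal, and smooth away from $C$. The second is a union of $d$ great spheres. Integrating in join coordinates gives
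$$\mathcal H^n(\Lambda)=\frac{\mathcal H^{n-2}(M)}{\mathcal H^{n-2}(\mathbb S^{n-2})}\,\mathcal H^n(\mathbb S^n)=c_n\mathcal H^n(\mathbb S^n).\tag{2.1}$$

Define
$$\mu(v,z)=(v,\bar z),\qquad\rho(v,z)=(\iota v,e^{2i\alpha}\bar z),\qquad\mathcal G_k=\langle K,\mu,\rho\rangle .$$
Each $\gamma\in\mathcal G_k$ multiplies $P$ and $\operatorname{Re}z^d$ by the same sign $\chi(\gamma)$, and $\chi(\rho)=-1$. Consider the open sets
$$W=\{|y|<x\tan\alpha\},\qquad O=W\cap\{P>0\},\qquad T=W\cap\{P<0\}.$$
The images of $T$ under $\mathcal G_k$ are the $2d$ components of $\{P\cdot\operatorname{Re}z^d<0\}$, and the stabilizer of $T$ is $\langle K,\mu\rangle$. The boundary of $T$ is the disjoint union of the following sets:

- the face $A=(W\cap\Lambda)\setminus C$ and the arc $I=W\cap C$;
- the faces $B_\pm=\{z\ne0,\ \theta=\pm\alpha,\ P<0\}$ and the crease $N=\{z=0,\ P<0\}$;
- the contour $L=\partial W\cap\Lambda$.

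The three faces are connected minimal hypersurfaces. The contour consists of two smooth *ridges* $R_\pm=\{z\neq0,\ v\ne0,\ \theta=\pm\alpha,\ P=0\}$ and the set
$$Z=M\cup\{q_+,q_-\},\qquad q_\pm=(0,e^{\pm i\alpha}).$$
Along $R_\pm$ the faces $A$ and $B_\pm$ meet at a right angle.

Let $e=(0,1)\in I$. For a unit vector $w=(v,y)\in V\times\mathbb R$ orthogonal to $e$, let $c_w$ be the geodesic segment from $e$ to $\partial W$ with initial direction $w$. These segments cover $\overline W$ and meet only at $e$. If $P(v)<0$, then $c_w$ runs through $T$ and ends on $B_+\cup B_-\cup N$. If $P(v)=0$, it ends on $L$.

**Definition 2.1.** A *patch* is a $\langle K,\mu\rangle$-invariant hypersurface $\Pi\subset T$ with closure $\Pi\cup L$ which meets every segment $c_w$ with $P(v)<0$ exactly once. We set $\Sigma(\Pi)=\bigcup_{\gamma\in\mathcal G_k}\gamma\overline\Pi$.

For a patch, radial projection from $e$ is a continuous bijection, and hence a $K$-equivariant homeomorphism,
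$$\overline\Pi\longrightarrow\{w=(v,y):|w|=1,\ P(v)\le0\}.\tag{2.2}$$
Thus $\overline\Pi$ cuts $\overline W$ into two compact sets. The set $H\supset O$ is star-shaped about $e$. The set $H'$ strongly deformation retracts along the segments onto $\partial W\cap\{P\le0\}$. The union
$$\Omega=\bigcup_{\chi(\gamma)=1}\gamma H\ \cup\bigcup_{\chi(\gamma)=-1}\gamma H'\tag{2.3}$$
is a compact domain with boundary $\Sigma(\Pi)$, and $\rho\Omega$ is the closure of its complement.

**Lemma 2.2.** *If $\Pi$ is a patch and $\Sigma=\Sigma(\Pi)$ is a real-analytic hypersurface, then $\Sigma$ is diffeomorphic to $\#_kX_n$.*

*Proof.* **Fundamental group.** By (2.2), $\overline\Pi/K$ is a triangle with vertices $q_-$, $M/K$, $q_+$. Two sides come from the ridges, and the third consists of non-principal orbits. The $2d$ images of this triangle are glued cyclically along the ridges. So $\Sigma/K$ is a closed disc with centre $M/K$, whose interior consists exactly of the principal orbits.

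Let $\Sigma^*\subset\Sigma$ be the union of the principal orbits. The orbit map, together with the normal projection of $v/|v|$ to $M$, identifies $\Sigma^*$ with the product of an open disc and $M$. Hence $\Sigma^*$ deformation retracts onto $M$. Now $M$ is null-homotopic in $\Sigma$, being the base of the cone $\overline{R_+}$ with vertex $q_+$. Since $\Sigma\setminus\Sigma^*$ is a finite union of submanifolds of codimension at least $2$, the map $\pi_1(\Sigma^*)\to\pi_1(\Sigma)$ is onto. Thus $\Sigma$ is connected and simply connected.

**Homology.** The pieces in (2.3) are compact and semianalytic, so they can be triangulated simultaneously. A piece $\gamma H'$ meets the other pieces only in the set onto which it retracts, and that set lies in the union of the pieces $\gamma H$. Hence $\Omega$ deformation retracts onto the union of the $d$ pieces $\gamma H$. These are contractible, and any two of them meet exactly in $\{z=0,\ P\ge0\}\simeq F$. Therefore $\Omega$ is homotopy equivalent to a wedge of $k$ suspensions of $F$. The same holds for $\rho\Omega$, and the Mayer–Vietoris sequence gives
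$$H_i(\Sigma)\cong\widetilde H_{i-1}(F)^{\oplus2k}\qquad(1\le i\le n-1).\tag{2.4}$$

**Diffeomorphism type.** As a hypersurface of a sphere, $\Sigma$ is stably parallelizable, hence spin.

- Let $n=4$. A closed, simply connected $4$-manifold with an effective smooth action of the $2$-torus is diffeomorphic to a connected sum of copies of $S^4$, $\pm\mathbb{CP}^2$ and $S^2\times S^2$ [15]. The torus $K$ acts effectively on $\Sigma$. Since $\Sigma$ is spin and $b_2(\Sigma)=2k$, we obtain $\#_k(S^2\times S^2)$.
- Let $n=5$. Closed, simply connected spin $5$-manifolds are classified up to diffeomorphism by $H_2$ [20]. Here $H_2(\Sigma)=\mathbb Z_2^{2k}$.
- Let $n=6$. A closed $2$-connected $6$-manifold is diffeomorphic to $S^6$ or to a connected sum of copies of $S^3\times S^3$ [21]. Here $H_2(\Sigma)=0$ and $b_3(\Sigma)=2k$. ∎

## 3 Construction of equivariant competitors

For $0<t<\frac\pi2$ the hypersurfaces
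$$\{\cos t\cdot P+\sin t\cdot\operatorname{Re}z^d=0\}$$
fuse $\Lambda$ with $D$. They are $\mathcal G_k$-invariant, they contain $\Lambda\cap D$, and they sweep out $T$ from $A$ to $B=B_+\cup B_-$. We enlarge this family to the class $\mathcal A$ of all sets $E$ of finite perimeter with $O\subset E\subset W$. To each such set we associate the integral current
$$S_E=\partial[E]-(\partial[W])\llcorner\{P>0\}.$$
It has multiplicity one and is supported in $\overline T$. Its boundary is $L$ with multiplicity one, and its mass is
$$\mathbf M(S_E)=\operatorname{Per}(E)-\mathcal H^n(\partial W\cap\{P>0\}).$$

**Lemma 3.1.** *There is a $\langle K,\mu\rangle$-invariant set $E$ of least perimeter in $\mathcal A$. The current $S=S_E$ has the following properties.*

1. *Its mass in any ball of radius $r$ is at most $c\,r^n$, with $c$ independent of the ball.*
2. *Every point of $\mathbb S\setminus C$ has a neighbourhood in which $S$ is mass-minimizing among all integral currents, without the constraint of lying in $\overline T$.*

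*Proof.* Minimizers exist by compactness. The inequality
$$\operatorname{Per}(E\cup E')+\operatorname{Per}(E\cap E')\le\operatorname{Per}(E)+\operatorname{Per}(E')$$
shows that unions of minimizers are minimizers. So there is a largest minimizer $E$, and it is invariant under every isometry preserving $O$ and $W$. Claim 1 follows by comparing $E$ with $E\cup(U\cap W)$ for a ball $U$.

For claim 2, we first note that
$$\mathbf M(S)\le\mathbf M(S+\partial Y)\quad\text{for every integral $(n+1)$-current $Y$ supported in }\overline T.\tag{3.1}$$
Indeed, $Y$ is given by an integer-valued $BV$ function $h$ vanishing outside $T$. The set $\{1_E+h\ge1\}$ belongs to $\mathcal A$, and its perimeter is at most the total variation of $1_E+h$.

Let $q\in\overline T\setminus C$. We construct, on a small ball $U$ around $q$, a Lipschitz map $\Phi\colon U\to\overline T$ which fixes $U\cap\overline T$ and does not increase $n$-dimensional volume.

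If $q\notin\Lambda$, choose $U$ disjoint from $\Lambda$ and let $\Phi_1$ be the identity. If $q\in\Lambda$, move $\Lambda$ by a Killing field transverse to it at $q$. This foliates a neighbourhood of $q$ by minimal hypersurfaces. The unit normal $\xi$ of the foliation is divergence-free, so the $n$-form $\omega=i_\xi\mathrm{vol}$ is closed, and $i_\xi\omega=0$. If $\pi$ denotes the projection to $\Lambda$ along the flow lines of $\xi$, it follows that $\pi^*\mathrm{vol}_\Lambda=\omega$. Since $\omega$ has comass one, the Jacobian of $\pi$ on any $n$-plane is at most one. Let $\Phi_1$ be $\pi$ on $\{P>0\}$ and the identity on $\{P\le0\}$.

The reflections of $z$ in the lines $\theta=\pm\alpha$ generate a dihedral group with fundamental domain $\overline W$. The folding map $\Phi_2\colon\mathbb S\to\overline W$ is $1$-Lipschitz and preserves $P$. Thus $\Phi=\Phi_2\circ\Phi_1$ has the required properties.

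If $Y$ is supported in $U$, then (3.1) gives $\mathbf M(S)\le\mathbf M(S+\partial\Phi_\#Y)\le\mathbf M(S+\partial Y)$. ∎

From now on $E$ and $S$ are as in Lemma 3.1.

## 4 Volume estimate

The next lemma separates the minimizer from both ends of the fused family.

**Lemma 4.1.** $\mathbf M(S)<\min\{\mathcal H^n(A),\mathcal H^n(B)\}$.

*Proof.* The two numbers on the right are the masses of $S_O$ and $S_W$. It suffices to improve on both competitors.

Let $\eta\ge0$ be a nonzero smooth function with compact support in $N$. Remove from $W$ the points near $N$ with $x<\varepsilon\eta(v/|v|)$. The resulting set belongs to $\mathcal A$, and the perimeter changes by
$$-2\varepsilon\,\frac{1-\sin\alpha}{\cos\alpha}\int_N\eta+O(\varepsilon^2).$$
This is negative for small $\varepsilon>0$.

Next, parametrize $A$ by $(\sin t\cdot m,\ \cos t\cdot e^{i\theta})$, where $m\in M$, $0<t<\frac\pi2$ and $|\theta|<\alpha$. The induced metric is $dt^2+\sin^2t\,g_M+\cos^2t\,d\theta^2$, and $|\mathrm{II}|^2=\kappa/\sin^2t$. For $n=4,5,6$ we have $\kappa=2,6,4$ respectively, so in each case
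$$\kappa>\tfrac14(n-3)^2.\tag{4.1}$$
The right-hand side is the best constant in Hardy's inequality for the weight $s^{n-2}$. Hence there is a nonnegative $h\in C_c^\infty(0,\infty)$ with
$$J=\int_0^\infty\Bigl(h'^2-\frac{\kappa h^2}{s^2}\Bigr)s^{n-2}\,ds<0 .$$
Take a nonzero, nonnegative $\zeta\in C_c^\infty(-\alpha,\alpha)$ and put $f_\varepsilon=\zeta(\theta)h(t/\varepsilon)$. As $\varepsilon\to0$,
$$\varepsilon^{3-n}\int_A\bigl(|\nabla f_\varepsilon|^2-(|\mathrm{II}|^2+n)f_\varepsilon^2\bigr)\longrightarrow J\,\mathcal H^{n-2}(M)\int\zeta^2<0 .$$
For small $\varepsilon$, pushing $A$ into $T$ with normal speed $f_\varepsilon\geq 0$ therefore decreases its volume, through competitors in $\mathcal A$. ∎

**Remark 4.2.** For $V=\mathbb R^p\times\mathbb R^p$ with $p\ge4$, inequality (4.1) fails. For $V=\mathbb R^p\times\mathbb R^q$ with $p\ne q$, there is no involution $\iota$. Our argument covers neither case.

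## 5 Topological and geometric control

In Section 5.1 we show that the minimizer is a patch. Section 5.2 proves that its images fit together smoothly, and establishes the first three claims of Theorem 1.1. Section 5.3 treats the index, and Section 5.4 deduces Corollary 1.2.

We use the following regularity theorems for hypersurfaces of dimension $n\le6$ in a Riemannian manifold.

- **(R1)** A locally mass-minimizing integral current is supported on a smooth embedded hypersurface away from its boundary [19, §37].
- **(R2)** Near a point where its boundary is a smooth submanifold with multiplicity one, the support of such a current is a smooth embedded hypersurface, with or without boundary [7, 22].
- **(R3)** Let a two-sided, embedded, stable minimal hypersurface in an open set have volume at most $c\,r^n$ in balls of radius $r$. If taking its relative closure adds only an $\mathcal H^{n-2}$-null set, then this closure is a smooth embedded hypersurface [17].
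- **(R4)** A stationary integral varifold is a smooth hypersurface near every point of density one [1].

### 5.1 The fundamental patch

Let $\Pi=\operatorname{spt}S\setminus(L\cup I)$. By Lemma 3.1 and (R1), this is a smooth embedded minimal hypersurface. Let $\nu$ be its unit normal pointing out of $E$. Regarding $\nu$ as a vector in $V\times\mathbb C$, we write $\nu_x,\nu_y$ for its last two components.

**Lemma 5.1.** *The hypersurface $\Pi$ is stable and lies in $T$, and $\operatorname{spt}S=\Pi\cup L$. The set $\Pi\cup R_+\cup R_-$ is a smooth hypersurface with boundary. Moreover, $\nu_x<0$ on $R_\pm$ and $\nu_y>0$ on $R_+$.*

*Proof.* A smooth hypersurface without boundary cannot lie in a wedge of angle less than $\pi$ and touch its edge. So $\Pi\cap N=\emptyset$. If $\Pi$ touched one of the connected faces $A$ or $B_\pm$, it would contain that face, by the strong maximum principle. Being $\mu$-invariant, it would then contain $A$ or $B$. This contradicts Lemma 4.1. Hence $\Pi\subset T$. It is stable because variations supported in $T$ are admissible.

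Since $\mathcal H^{n-2}(I)=0$, (R3) shows that $\operatorname{spt}S\cap W$ is smooth. Suppose that it contains a point of $I$. The connected group $K$ fixes this point and hence the normal there, so the tangent space is $V$. Then $\operatorname{spt}S$ is locally a graph over $V$ and contains points with $P>0$, which is impossible. Thus $\operatorname{spt}S=\Pi\cup L$.

At a point of $R_\pm$ we apply (R2). The case without boundary is excluded, because $\overline T$ is a right-angled wedge there. By Hopf's boundary lemma, $\Pi$ is tangent to neither $A$ nor $B_\pm$ along $R_\pm$.

The normal plane of $R_+$ is spanned by $e_\theta=(0,ie^{i\alpha})$ and the unit normal $e_\Lambda\in V$ of $\Lambda$ pointing into $\{P<0\}$. The inward conormal of $\Pi$ is therefore $-\beta_1e_\theta+\beta_2e_\Lambda$ with $\beta_1,\beta_2>0$. The set $E$ lies on the side of $A$, so $\nu=\beta_2e_\theta+\beta_1e_\Lambda$. This gives
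$$\nu_x=-\beta_2\sin\alpha<0,\qquad\nu_y=\beta_2\cos\alpha>0\qquad\text{on }R_+ .$$
The claim on $R_-$ follows by applying $\mu$. ∎

The set $Z$ can be covered by $O(r^{2-n})$ balls of radius $r$. By Lemma 3.1, its $r$-neighbourhood $Z_r$ satisfies
$$\mathcal H^n(\Pi\cap Z_r)\le c\,r^2.\tag{5.1}$$
The logarithmic cutoff construction thus gives Lipschitz functions $0\le\eta_j\le1$ which vanish near $Z$, converge to $1$ on $\Pi$, and satisfy $\int_\Pi|\nabla\eta_j|^2\to0$.

**Lemma 5.2.** *We have $\nu_x<0$ on $\Pi$ and $\nu_y\ge0$ on $\Pi\cap\{y>0\}$. Moreover, $\Pi$ is a patch, and $E=H$ up to a null set.*

*Proof.* Each component $u$ of $\nu$ satisfies $\Delta u+|\mathrm{II}|^2u=0$. Let $f$ be one of the functions
$$\max\{\nu_x,0\},\qquad 1_{\{y>0\}}\max\{-\nu_y,0\}.$$
Both are locally Lipschitz on $\Pi$, since $\nu_y$ is odd under $\mu$. By Lemma 5.1 both vanish near $R_\pm$, so $\eta_jf$ has compact support in $\Pi$. Testing the equation with $\eta_j^2f$ and using stability, we obtain
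$$n\int_\Pi\eta_j^2f^2\le\int_\Pi\bigl(|\nabla(\eta_jf)|^2-|\mathrm{II}|^2\eta_j^2f^2\bigr)=\int_\Pi f^2|\nabla\eta_j|^2\longrightarrow0 .$$
Hence $f=0$.

The closure of every component of $\Pi$ meets $R_+\cup R_-$. Otherwise the restriction of $\eta_j$ to that component would have compact support and would violate stability for large $j$. So $\nu_x$ does not vanish identically on any component, and the strong maximum principle gives $\nu_x<0$.

Since $\operatorname{spt}S=\Pi\cup L$, the function $1_E$ is almost everywhere constant near each point of $A\cup I\cup B\cup N$. It equals $1$ near $A\cup I$, which lies in the closure of $O$. It equals $0$ near $B\cup N$, which lies in $\partial W$. Thus every segment $c_w$ with $P(v)<0$ starts in $E$ and ends outside $E$. Its velocity is a positive multiple of $-\nabla x$. As $\nu_x<0$, it can only cross $\Pi$ transversally and in the direction leaving $E$. It therefore meets $\Pi$ exactly once. ∎

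### 5.2 Smoothness, topology and volume

We define $\Sigma_k=\Sigma(\Pi)$, and let $\Omega$ be the domain (2.3).

**Proposition 5.3.** *$\Sigma_k$ is a smooth, closed, embedded minimal hypersurface.*

*Proof.* The $2d$ images of $\Pi$ lie in disjoint images of $T$. By symmetry it suffices to examine $R_+$, $q_+$ and $M$.

**The ridge.** Exactly two images of $\Pi$ abut $R_+$, namely $\Pi$ and $\rho\Pi$. Let $q\in R_+$. Since $K$ is transitive on $M$, there is $g\in K$ such that $g\rho$ fixes $q$. This isometry reverses both $e_\theta$ and $e_\Lambda$, and it maps $\Pi$ to $\rho\Pi$. So the two conormals at $q$ are opposite. The union is a $C^1$ hypersurface which solves the minimal surface equation weakly, and is therefore smooth.

Thus $\Sigma_k$ is smooth away from $\mathcal G_kZ$. By (5.1) and a cutoff argument, it defines a stationary integral varifold in all of $\mathbb S$. We extend $\nu$ as the outward normal of $\Omega$.

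**The point $q_+$.** Consider the Jacobi field
$$u=\langle\nu,\partial_\theta\rangle=x\nu_y-y\nu_x.\tag{5.2}$$
By Lemmas 5.1 and 5.2 it is positive on $(\Pi\cap\{y>0\})\cup R_+$. The map $\rho$ reverses both $\nu$ and $\partial_\theta$, so $u\circ\rho=u$. Hence $u>0$ on
$$\bigl(\Sigma_k\cap\{z\neq0,\ 0<\theta<2\alpha\}\bigr)\setminus\{q_+\}.$$
A positive Jacobi field implies stability, so (R3) shows that $\Sigma_k$ is smooth at $q_+$.

**The set $M$.** Let $q\in M$, and choose rescalings at $q$ along which $\Sigma_k$ converges to a tangent cone. By Lemma 3.1 and the compactness theorem for minimizing currents [19, §34], a subsequence of the rescalings of $S$ converges to a minimizing current $S_\infty$, and the mass measures converge as well.

The tangent cone is the sum of $2d$ isometric copies of the varifold of $S_\infty$. These lie in the tangent cones of the images of $\overline T$, which overlap only in sets of dimension $n-1$. Hence $S_\infty$ is supported on a cone. By $K$-invariance, it is also invariant under translations along $T_qM$. Its cross-section is therefore a two-dimensional minimizing cone in $\mathbb R\times\mathbb C$. This cone lies in $\{(s,z):s\geq0,\ |y|\le x\tan\alpha\}$ and is bounded by the two rays $\{s=0,\ \theta=\pm\alpha\}$.

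By (R1), the link consists of great circles and of great circle arcs ending at the two boundary points. It lies in an open hemisphere, so it is the short arc between these points. The boundary condition forces multiplicity one. Thus the cross-section is a flat sector of angle $2\alpha$, and the density of $\Sigma_k$ at $q$ is $2d\cdot\frac{2\alpha}{2\pi}=1$. Now (R4) applies. ∎

*Proof of Theorem 1.1, claims 1–3.* Minimal hypersurfaces of $\mathbb S$ are real-analytic, so claim 1 follows from Lemma 2.2. Claim 3 holds because $\mathcal G_kL=\Lambda\cap D$ and $\rho$ exchanges the two sides. Lemma 4.1 and (2.1) give
$$\mathcal H^n(\Sigma_k)=2d\,\mathbf M(S)<2d\,\mathcal H^n(A)=\mathcal H^n(\Lambda)=c_n\mathcal H^n(\mathbb S^n).\tag{5.3}$$

It remains to prove the convergence. Let $G$ be the image of $\Omega\cap\{P<0,\ z\ne0\}$ under the $1$-Lipschitz map $(v,z)\mapsto(v,|z|)\in\mathbb S^n$. The circle lying over a point of $G$ meets $\Omega$ in each of the $d$ wedges where $\operatorname{Re}z^d>0$. It misses $\Omega$ in the other $d$ wedges. So it meets $\Sigma_k$ at least $d$ times, and the area formula yields $\mathcal H^n(G)\le\mathcal H^n(\Lambda)/d$. Consequently
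$$\mathcal H^{n+1}(\Omega\cap\{P<0\})\le2\pi\,\mathcal H^n(\Lambda)/d .$$
Applying $\rho$ gives the same bound for $\{P>0\}\setminus\Omega$. Hence $\Omega\to\{P>0\}$ in $L^1$ as $k\to\infty$. By (5.3) and lower semicontinuity, the perimeters converge to $\mathcal H^n(\Lambda)$. Reshetnyak's continuity theorem then gives varifold convergence to $\Lambda$ with multiplicity one. ∎

### 5.3 Morse index lower bound

*Proof of Theorem 1.1, claim 4.* The Jacobi field (5.2) is odd under the reflections of $z$ in the lines $\theta\in2\alpha\mathbb Z$. It therefore vanishes on the corresponding $d$ great spheres. It is nontrivial in each of the $2d$ sectors between them, so it has at least $2d$ nodal domains. By Courant's nodal domain theorem, the Jacobi operator has at least $2d-1=2k+1$ negative eigenvalues. ∎

### 5.4 Distinctness and classification

By (2.4), the hypersurfaces $\Sigma_k$ of a given dimension have pairwise different homology. In particular, no two of them are congruent.

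*Proof of Corollary 1.2.* Let $Y\subset\mathbb S^5$ be a closed, simply connected, smooth hypersurface. It is stably parallelizable, so its intersection form is even and has signature zero. Such a unimodular form is a sum of $k\ge0$ hyperbolic planes. By Freedman's theorem [6], closed, simply connected $4$-manifolds with the same even form are homeomorphic. Hence $Y$ is homeomorphic to $S^4$ if $k=0$, and to $\#_k(S^2\times S^2)$ otherwise. The first is realized by the equator and the others by Theorem 1.1. This proves claim 1.

Claim 2 follows from Theorem 1.1 and the classification [21] recalled in the proof of Lemma 2.2. For $n=5$, equation (2.4) shows that $\Sigma_k$ is a rational homology sphere with $H_2=\mathbb Z_2^{2k}$. Its volume is less than $2\mathcal H^5(\mathbb S^5)$ by (5.3), which proves claim 3. ∎
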